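\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sgn}{sgn}

\title{Smooth fixed points of near-identity recursions\\ and applications to resonant shock oscillations\\ in closed tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The first part of this paper treats recursions in which the argument of the old function is shifted by an amount of order $\eps$ that depends on the new function and on a parameter. Such recursions are in general not differentiable, and they contract only at the rate $\eps$. We show that they have an attracting fixed point whose derivatives, including those with respect to the parameter, are bounded uniformly in $\eps$.

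The second part treats the undamped barotropic Euler equations in a closed tube whose ends vibrate with amplitude $\eps^2$ near an acoustic eigenfrequency. In 1964 Chester derived formally a periodic response of amplitude $\eps$, with shocks running back and forth. We prove that the equations have an exact time-periodic entropy solution of this form. The result holds for every genuinely nonlinear pressure law, at every eigenfrequency, and throughout the interior of the resonance band. At the fundamental frequency we also prove exponential stability.
\end{abstract}

\section{Introduction}

We begin with recursions $z\mapsto Z$ of the type
\begin{equation}\label{rec0}
(1+\eps w'(\tau))Z(\tau)=z\bigl(\tau-\eps w(\tau)+\eps Z(\tau)+\eps^2a(\tau)\bigr)+\eps^2b(\tau).
\end{equation}
The function $w$ is given and has a repelling zero, while $a$ and $b$ depend nonlocally on $z$ and on a parameter $\la$. Since $z$ and $\la$ move the point at which $z$ is evaluated, the map $(\la,z)\mapsto Z$ is in general not differentiable in any space $C^k$. Moreover, it tends to the identity as $\eps\to0$. We prove that it has an attracting fixed point nevertheless, and that this fixed point is smooth in $\tau$ and $\la$.

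We then apply this to the equations of a barotropic gas in mass coordinates,
\begin{equation}\label{euler}
\p_tv-\p_xu=0,\qquad \p_tu+(1+\eps\la)^{-2}\p_xp(v)=0,\qquad x\in(0,n),
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
u(t,0)=\eps^2W_0'(t),\qquad u(t,n)=\eps^2W_1'(t)
\end{equation}
and the volume condition
\begin{equation}\label{vol}
\int_0^nv(t,x)\,dx=n+\eps^2\bigl(W_1(t)-W_0(t)\bigr).
\end{equation}
Here $v$ is the specific volume, $u$ is the velocity, and $\eps^2W_0$, $\eps^2W_1$ are the displacements of the two walls. The units are such that $p'(1)=-1$ and that $W_0,W_1$ have period $2$. For a positive integer $n$, the driving frequency is then $1+\eps\la$ times the $n$-th acoustic eigenfrequency of the tube.

At $\la=0$ linear acoustics predicts unbounded growth. In experiments one sees instead a periodic motion of amplitude $\eps$ which contains shocks. Betchov \cite{Be} and Chester \cite{Ch} computed its leading term formally. To our knowledge it has remained open whether \eqref{euler}--\eqref{vol} has an exact periodic solution of this kind. Theorem \ref{thm:ex} shows that it has one, for every $n$ and every $\la$ inside Chester's band, and that the solution depends smoothly on $\la$. Theorem \ref{thm:st} shows that for $n=1$ it attracts nearby solutions exponentially. Earlier rigorous work is discussed in Remark \ref{lit}.

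The method comes from the work of Kmit and Recke \cite{KR} on periodic solutions of semilinear hyperbolic systems. They integrate along characteristics and obtain equations with parameter dependent shifts, which are not differentiable. They observe that a contraction in the supremum norm is enough, because the derivatives of the solution obey the same contraction up to terms of lower order. They also use the fact that integration along a characteristic of one family smooths a wave of the other family. We use both observations.

What we cannot use is their nonresonance condition. For two equations it requires that a wave change its amplitude during a round trip, whereas our walls reflect perfectly. The shock takes the place of this condition. Characteristics drift away from one repelling periodic characteristic and are absorbed by the shock, and this yields a contraction of order $\eps$ per round trip. The smoothing effect is what makes the interaction of the two families, of order $\eps^2$, too weak to destroy the contraction.

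\begin{rem}
The results are perturbative, and the admissible size of $\eps$ depends on the number of derivatives required. We do not treat the edges or the exterior of the resonance band. Stability is proved only for $n=1$ and for Lipschitz perturbations. We do not prove uniqueness among all periodic entropy solutions. The barotropic model is essential, since in a thermally insulated gas the shocks would raise the entropy in each period.
\end{rem}

Section \ref{sec:abs} contains the theorem on \eqref{rec0}. Section \ref{sec:ex} constructs the periodic solutions, and Section \ref{sec:st} proves stability. The rules for handling compositions and integrals are collected in Appendix \ref{app}.

\section{A fixed point theorem for near-identity recursions}\label{sec:abs}

\subsection{Setting and main result}

Fix an integer $k\ge1$ and a compact interval $L$, which may be a single point. All functions are defined on products of closed intervals and may depend on $\la\in L$. We count $\la$ among their variables but do not display it. We write $\|G\|_0$ for the supremum norm and $\|G\|_k$ for the largest of the $L^\infty$-norms of the derivatives of $G$ up to order $k$. Thus $\|G\|_k<\infty$ implies $G\in C^{k-1,1}$. The number $\eps>0$ is always sufficiently small, and $C$ and $O(\cdot)$ stand for bounds independent of $\eps$.

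Let $\PP$ be a metric space. A family of functions $G=G_{\pi,\eps}$, $\pi\in\PP$, with a common domain is called \emph{controlled over $\PP$} if
\begin{equation}\label{ctrl}
\|G_{\pi,\eps}\|_k\le C,\qquad \|G_{\pi,\eps}-G_{\tilde\pi,\eps}\|_0\le C\operatorname{dist}(\pi,\tilde\pi)
\end{equation}
for all $\pi,\tilde\pi\in\PP$. The symbol $\OO$ denotes any controlled family. Sets of functions always carry the metric given by $\|\cdot\|_0$.

Let $I$ be a compact interval with $0$ in its interior, and suppose
\begin{equation}\label{w}
w\in C^\infty(I),\qquad w'(0)>0,\qquad \tau w(\tau)>0\ \text{ for }\tau\ne0 .
\end{equation}
Let $\B_\rho$ be the set of functions $z$ on $I\times L$ with $\|z\|_k\le\rho$. Fix $\rho>0$ and an integer $m\ge1$, and put $z^0:=z$. Suppose that $z^j,a^j,b^j$, $j=1,\dots,m$, are controlled over $\B_\rho$ and satisfy
\begin{equation}\label{rec}
(1+\eps w')z^j=z^{j-1}(s^j)+\eps^2b^j,\qquad s^j:=\tau-\eps w+\eps z^j+\eps^2a^j\in I .
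\end{equation}
We consider the map $Tz:=z^m$.

\begin{thm}\label{thm:abs}
Suppose \eqref{w} and \eqref{rec}. Then there are $\eps_1,\delta,\mu,C>0$ such that the following holds for $\eps\le\eps_1$.

(i) If $z,\tilde z\in\B_\delta$, then all their iterates belong to $\B_\rho$, and
\[
\|T^\ell z-T^\ell\tilde z\|_0\le Ce^{-\mu\eps\ell}\|z-\tilde z\|_0,\qquad \ell=0,1,2,\dots
\]

(ii) The map $T$ has exactly one fixed point $\hat z\in\B_\delta$, and $\|\hat z^j\|_k\le C\eps$ for $j=0,\dots,m$.
\end{thm}

\begin{rem}
For $a^j=b^j=0$ the recursion \eqref{rec} is Hadamard's graph transform for the unstable manifold of a saddle of a planar map. Combining bounds in a strong norm with contraction in a weak norm is classical, see Lanford \cite{La}, and \cite{YGL} for state dependent delays. As in \cite{KR}, no differentiability with respect to $z$ is assumed. Unlike there, the contraction constant tends to one, so all terms of order $\eps$ have to be tracked.
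\end{rem}

\subsection{Proof of Theorem \ref{thm:abs}}

By \eqref{w} we can fix $K,\mu>0$ such that
\begin{equation}\label{K}
(i+1)w'(\tau)+2K\tau w(\tau)\ge3\mu\qquad\text{for }\tau\in I,\ i=0,\dots,k .
\end{equation}
Put $h(\tau):=e^{-K\tau^2}$. For $\nu\in(0,1)$ the norm
\[
\tn z:=\max_{i+l\le k}\nu^i\,\|h\,\p_\tau^i\p_\la^lz\|_0
\]
is equivalent to $\|z\|_k$.

\begin{lem}\label{lem:inv}
There is $\nu\in(0,1)$ such that for every sufficiently small $\delta_1>0$, all small $\eps$ and all $z$ with $\tn z\le\delta_1$ we have
\[
\tn{z^j}\le(1-\mu\eps)\tn{z^{j-1}}+C\eps^2\le\delta_1,\qquad j=1,\dots,m .
\]
\end{lem}

\begin{proof}
Write $z,Z,s$ for $z^{j-1},z^j,s^j$, and put $r:=\|z\|_k$. We have $\|s-\tau\|_k=O(\eps)$. Hence $(\tau,\la)\mapsto(s,\la)$ is bi-Lipschitz, and \eqref{rec} may be differentiated $k$ times almost everywhere. This gives first
\begin{equation}\label{rough}
\p_\tau^i\p_\la^lZ=(\p_\tau^i\p_\la^lz)(s)+O(\eps),\qquad i+l\le k .
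\end{equation}
Consequently $\|Z\|_k\le r+C\eps$ and $\|s-\tau+\eps w\|_k\le\eps(r+C\eps)$.

Now we differentiate \eqref{rec} again and keep the terms of order $\eps$. The function $w$ does not depend on $\la$, and the lower derivatives of $Z$ can be replaced by means of \eqref{rough}. We get
\begin{align*}
\p_\tau^i\p_\la^lZ={}&\bigl(1-(i+1)\eps w'\bigr)(\p_\tau^i\p_\la^lz)(s)\\
&+\eps\,O\Bigl(\sum_{i'<i}|(\p_\tau^{i'}\p_\la^lz)(s)|+r^2+\eps\Bigr).
\end{align*}
Furthermore,
\begin{equation}\label{h}
h(\tau)=h(s)\bigl(1-2K\eps\tau w(\tau)+\eps\,O(r+\eps)\bigr).
\end{equation}
Multiplying by $\nu^ih(\tau)$ and using \eqref{K}, we obtain
\[
\tn Z\le(1-3\mu\eps+C_1\nu\eps)\tn z+C_\nu\eps(\tn z^2+\eps),
\]
where $C_1$ does not depend on $\nu$. Choose $\nu$ with $C_1\nu\le\mu$. Then choose $\delta_1$ so small that $C_\nu\delta_1\le\mu$ and that $\tn z\le\delta_1$ implies $z\in\B_\rho$. For $\eps\le\mu\delta_1/C_\nu$ the claim follows by induction on $j$.
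\end{proof}

\begin{lem}\label{lem:con}
If $\delta_1$ and $\eps$ are small and $\tn z,\tn{\tilde z}\le\delta_1$, then
\[
\|h(Tz-T\tilde z)\|_0\le(1-\mu\eps)\|h(z-\tilde z)\|_0 .
\]
\end{lem}

\begin{proof}
Put $D_j:=\|h(z^j-\tilde z^j)\|_0$. By \eqref{rec},
\begin{align*}
(1+\eps w')(z^j-\tilde z^j)={}&(z^{j-1}-\tilde z^{j-1})(s^j)\\
&+\bigl(\tilde z^{j-1}(s^j)-\tilde z^{j-1}(\tilde s^j)\bigr)+\eps^2(b^j-\tilde b^j).
\end{align*}
Since $z^j,a^j,b^j$ are controlled, we have $|s^j-\tilde s^j|\le C\eps D_0$ and $|b^j-\tilde b^j|\le CD_0$. By Lemma \ref{lem:inv}, the Lipschitz constant of $\tilde z^{j-1}$ is $O(\delta_1)$. So \eqref{h} and \eqref{K} with $i=0$ give
\[
D_j\le(1-3\mu\eps)D_{j-1}+C\eps(\delta_1+\eps)(D_{j-1}+D_0)\le(1-2\mu\eps)D_{j-1}+\mu\eps D_0 .
\]
By induction, $D_j\le(1-\mu\eps)D_0$ for $j=1,\dots,m$.
\end{proof}

The set $\{\tn z\le\delta_1\}$ is complete with respect to $\|h\,\cdot\|_0$, and it contains a ball $\B_\delta$. By the two lemmas, $T$ maps it into itself and is a strict contraction. This proves (i) and gives a unique fixed point $\hat z$ in this set. Lemma \ref{lem:inv} yields $\tn{\hat z}\le(1-\mu\eps)\tn{\hat z}+mC\eps^2$. Hence $\tn{\hat z}=O(\eps)$, and the same bound follows for all $\hat z^j$. This proves (ii). \qed

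\section{Time-periodic shock oscillations at every resonance}\label{sec:ex}

\subsection{Setting and main result}

Let $p$ be smooth near $v=1$, and let $W_0,W_1$ be smooth and $2$-periodic. Suppose
\begin{equation}\label{p}
p'(1)=-1,\qquad \beta:=\tfrac14p''(1)\ne0 .
\end{equation}
The two walls act through the function
\[
F(\tau):=\frac{2\beta}{n}\bigl(W_0(\tau)-W_1(\tau+n)\bigr).
\]
We suppose that
\begin{equation}\label{F}
F''(0)<0,\qquad F(\tau)<F(0)\ \text{ for }\tau\notin2\Z .
\end{equation}
Up to a shift of time, this holds for an open and dense set of wall motions. Define
\[
w(\tau):=\sgn(\tau)\sqrt{F(0)-F(\tau)}\quad(|\tau|<2),\qquad \Lambda:=\frac12\int_0^2w\,d\tau .
\]
The function $w$ is smooth, satisfies \eqref{w} and solves $2ww'=-F'$.

The \emph{resonance band} is the interval $|\la|<\Lambda$. For such $\la$ put $\Phi:=\la-w$. There is exactly one $\theta_0=\theta_0(\la)\in(-2,0)$ with
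\[
\int_{\theta_0}^{\theta_0+2}\Phi\,d\tau=0 ,
\]
and it depends smoothly on $\la$. Indeed, the integral of $w$ over $(\theta,\theta+2)$ increases from $-2\Lambda$ to $2\Lambda$ with the derivative $2|w(\theta)|>0$. Let $\Psi$ be the $2$-periodic function which equals $\Phi$ on $(\theta_0,\theta_0+2)$. Chester's approximation is
\[
v_C:=1-\frac\eps{2\beta}\bigl(\Psi(t-x)+\Psi(t+x)\bigr),\qquad u_C:=\frac\eps{2\beta}\bigl(\Psi(t-x)-\Psi(t+x)\bigr).
\]

By an \emph{entropy solution} we mean a piecewise Lipschitz weak solution whose discontinuities satisfy the shock inequalities of Lax \cite{Lax}.

\begin{thm}\label{thm:ex}
Let $n,k\ge1$, suppose \eqref{p} and \eqref{F}, and let $L\subset(-\Lambda,\Lambda)$ be a compact interval. Then there are $\eps_1,C>0$ such that for all $\eps\le\eps_1$ and $\la\in L$ the problem \eqref{euler}--\eqref{vol} has an entropy solution $(\hat v,\hat u)$ which is $2$-periodic in $t$ and has the following properties.

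(i) Its discontinuities are two curves $t=\Sigma^\pm(x)$ and their translates by $2\Z$, where $|\Sigma^\pm(x)-\theta_0\mp x|\le C\eps$. The jump of $\hat v$ across them has modulus between $\eps/C$ and $C\eps$.

(ii) At distance greater than $C\eps$ from the lines $t\pm x\in\theta_0+2\Z$ we have
\[
|\hat v-v_C|+|\hat u-u_C|\le C\eps^2 .
\]

(iii) In each of the cells cut out by the shocks, $(\hat v,\hat u)$ is the restriction of a $C^{k-1,1}$-function of $(t,x,\la)$. The sides of the cells are graphs of $C^{k-1,1}$-functions of $(x,\la)$.
\end{thm}

\begin{rem}
Chester's own case is a fixed wall and a harmonic piston, say $W_0=0$ and $W_1=(-1)^{n+1}\alpha\cos\pi t$ with $\alpha\beta>0$. Then
\[
\Lambda=\frac4\pi\sqrt{\frac{\alpha\beta}n},\qquad \Phi(\tau)=\la-\frac{\pi\Lambda}2\sin\frac{\pi\tau}2,\qquad \cos\frac{\pi\theta_0}2=\frac\la\Lambda ,
\]
and $\Psi$ jumps by $\pi\sqrt{\Lambda^2-\la^2}$. The choice $p=v^{-2}/2$, $W_0=W_1$ describes shallow water in a horizontally shaken tank. For odd $n$ the theorem then gives the travelling bores computed formally in \cite{VW}.
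\end{rem}

\begin{rem}\label{lit}
We compare Theorem \ref{thm:ex} with earlier work.

Seymour and Mortell \cite{SM} neglect the interaction of the two families of waves. They arrive at a functional equation whose solutions are made of separatrices of a planar map. This picture guides our proof.

For the periodically forced Burgers equation, which is the scalar model of the problem, periodic entropy solutions were constructed by Jauslin, Kreiss and Moser \cite{JKM} and by E \cite{E}. For systems, weakly nonlinear approximations with shocks were justified by DiPerna and Majda \cite{DM} and by Schochet \cite{Sc}. Their results concern the Cauchy problem and do not produce periodic solutions.

Matsumura and Nishida \cite{MN} solved the periodic piston problem for a viscous gas. Without viscosity, Qu \cite{Qu} obtained classical periodic solutions of quasilinear systems under dissipative boundary conditions. Greenberg and Rascle \cite{GR} found periodic solutions for a specially designed constitutive law. Temple and Young \cite{TY} construct unforced periodic sound waves without shocks over a nonconstant entropy profile.

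The closest rigorous result known to us is that of Tsuge \cite{Ts}. He obtains bounded periodic weak solutions for an isentropic gas between fixed walls under a periodic body force. His compactness argument does not identify the shocks or the resonant profile, and it does not address stability.
\end{rem}

\subsection{Proof of Theorem \ref{thm:ex}}

Choose $d\in(0,1)$, $c_0>0$ and a compact interval $I\subset(-2,2)$ such that, for all $\la\in L$, we have $[\theta_0-2d,\theta_0+2+2d]\subset I$ and
\begin{equation}\label{c0}
\theta\in(-2,0),\quad \Phi(\theta)-\Phi(\theta+2)\ge4c_0\qquad\text{if }|\theta-\theta_0|\le d .
\end{equation}
Fix $\rho>0$ with $\rho\le c_0d/5$ and with $2\rho<|w|$ at both endpoints of $I$. Functions on $I$ are extended to $\R$ by the linear operator $E$ of Appendix \ref{app}, which we do not display. Lemma \ref{A1} will be used without mention.

Put $c(v):=\sqrt{-p'(v)}/(1+\eps\la)$ and introduce the scaled Riemann invariants
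\[
R:=\frac\beta\eps\Bigl(\int_v^1c+u\Bigr),\qquad S:=\frac\beta\eps\Bigl(\int_v^1c-u\Bigr).
\]
With $\zeta:=R+S$, Taylor's formula gives
\begin{equation}\label{vu}
u=\frac\eps{2\beta}(R-S),\qquad v=1-\frac\eps{2\beta}\zeta+\eps^2V(\zeta),\qquad \frac1c=1+\eps N(\zeta).
\end{equation}
Here $V$ and $N$ are smooth in $(\zeta,\la,\eps)$ up to $\eps=0$, and $N=\la-\zeta$ at $\eps=0$. For Lipschitz functions, \eqref{euler} is equivalent to
\begin{equation}\label{RS}
\p_xR+(1+\eps N)\p_tR=0,\qquad \p_xS-(1+\eps N)\p_tS=0 .
\end{equation}
Put $q_i:=\beta W_0'-iF'/2$ for $i=0,\dots,n$. Then \eqref{bc} reads
\begin{equation}\label{bc2}
(R-S)(t,i)=2\eps q_i(t-i)\qquad\text{for }i=0\text{ and }i=n .
\end{equation}

Consider a discontinuity $t=\sigma(x)$ with $\sigma'>0$. We mark the later side (behind it) by $+$ and the earlier side (ahead of it) by $-$. Let $\bar c$ be the quadratic mean of $c$ between $v^-$ and $v^+$. The Rankine--Hugoniot conditions are $\sigma'=1/\bar c$ and $[u]=-\bar c[v]$. The second one means
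\[
[S]=\frac\beta\eps\Bigl(\bar c[v]-\int_{v^-}^{v^+}c\Bigr).
\]
The quadratic and the arithmetic mean of $c$ differ by a smooth multiple of $[v]^2$. So the two conditions take the form
\begin{equation}\label{RH}
\sigma'=1+\eps N^*(\zeta^-,\zeta^+),\qquad S^+=S^-+\eps^2H(\zeta^-,\zeta^+),
\end{equation}
with smooth $N^*$ and $H$, and $N^*=\la-(\zeta^-+\zeta^+)/2$ at $\eps=0$. The inequalities of Lax are $N(\zeta^+)<N^*<N(\zeta^-)$. They hold for small $\eps$ if $\zeta^+-\zeta^-\ge c_0$. Discontinuities moving to the left are reduced to this case by reflecting $x$ and exchanging $R$ and $S$.

We describe solutions of \eqref{RS} by their values on a line $x=i$. Let $\tau$ be the time up to an integer shift. Let $(y,P,Q)$ be either $(x-i,R,S)$ or $(i-x,S,R)$. In both cases $P,Q$ satisfy \eqref{RS} in the variables $(\tau,y)$.

\begin{lem}\label{lem:wave}
Let $P_0,Q_0$ be controlled functions on $\R$. Then \eqref{RS} has a controlled solution on $\R\times[-3,3]$ of the form
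\[
P=P_0(\xi),\quad Q=Q_0(\eta),\qquad \xi=\tau-y+\eps\OO,\quad \eta=\tau+y+\eps\OO .
\]
Here $\xi$ and $\eta$ are the times at which the two characteristics through $(\tau,y)$ meet $y=0$.
\end{lem}

\begin{proof}
For given $(P,Q)$, define $\xi$ and $\eta$ by solving $d\tau/dy=\pm(1+\eps N(P+Q))$. By Lemma \ref{A3} they have the stated form. Lemma \ref{A2} applies to the map $(P,Q)\mapsto(P_0(\xi),Q_0(\eta))$. Its fixed point is constant along the respective characteristics, so it solves \eqref{RS}.
\end{proof}

We call this solution the \emph{wave} with data $P_0,Q_0$.

Next consider two waves $(P^+,Q^+)$ and $(P^-,Q^-)$ on neighbouring lines, with their $y$-axes pointing towards each other. Suppose that the point with coordinates $(\tau,y)$ for the first wave has coordinates $(\tau+1,1-y)$ for the second. A \emph{front} is a curve $\tau=\sigma(y)$, $-2\le y\le3$, which solves the first equation in \eqref{RH} with
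\[
\zeta^+=(P^++Q^+)(\sigma,y),\qquad \zeta^-=(P^-+Q^-)(\sigma+1,1-y).
\]
The second equation in \eqref{RH} becomes $Q^+=P^-+\eps^2H$.

Let $\theta$ be controlled, with $|\theta-\theta_0|\le d$. By Lemma \ref{A3}, a front through a point of the form $(\theta,0)+\eps\OO$ or $(\theta+1,1)+\eps\OO$ satisfies $\sigma=\theta+y+\eps\OO$. The following lemma is where the smoothing effect enters.

\begin{lem}\label{lem:cross}
For such a front there are controlled functions $A,B$ on $I$, determined by the two waves and the front, with the following property. Suppose that
\begin{equation}\label{trans}
Q_0^+(\tau)=P_0^-(\tau-\eps A(\tau))+\eps^2B(\tau)\qquad\text{for }\tau\in I .
\end{equation}
Then both Rankine--Hugoniot conditions hold for $-d/4\le y\le1+d/4$, and there
\begin{equation}\label{jump}
\zeta^+-\zeta^-=P_0^+(\theta)-Q_0^-(\theta+2)+O(\eps).
\end{equation}
Moreover,
\begin{equation}\label{A}
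A(\tau)=\la-Q_0^+(\tau)-\frac12\int_\tau^{\theta+2}Q_0^--\frac12\int_\theta^\tau P_0^++\eps\OO .
\end{equation}
\end{lem}

\begin{proof}
On the front both $\eta^+$ and $\xi^-$ have the form $\theta+2y+\eps\OO$. By Lemma \ref{A3}, for $\tau\in I$ there is exactly one point of the front with $\eta^+=\tau$. Its position is $y=Y(\tau)=(\tau-\theta)/2+\eps\OO$, which lies in $(-1,2)$. Define $A$ by $\xi^-=\tau-\eps A$ at this point, and let $B$ be the value of $H$ there. Then $A$ and $B$ are controlled, and \eqref{trans} is the second jump condition at this point. The points with $-d/4\le y\le1+d/4$ have $\eta^+\in I$, so they are all covered. On the front we also have $\xi^+=\theta+O(\eps)$ and $\eta^-=\theta+2+O(\eps)$. This gives \eqref{jump}.

Follow the characteristic of $P^-$ from its line to the front, and then the characteristic of $Q^+$ from the front to the other line. The total time is $1+\eps A$. Hence
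\[
A=\int_0^{1-Y}N(P^-+Q^-)\,dy+\int_0^YN(P^++Q^+)\,dy ,
\]
where each integral is taken along its characteristic, in the coordinate $y$ of its own wave. By \eqref{trans}, on the first characteristic
\[
P^-=Q_0^+(\tau)+\eps^2\OO,\qquad Q^-=Q_0^-(\tau+2y+\eps\OO).
\]
On the second one,
\[
Q^+=Q_0^+(\tau),\qquad P^+=P_0^+(\tau-2y+\eps\OO).
\]
We have $N=\la-\zeta+\eps\OO$, $\tau+2(1-Y)=\theta+2+\eps\OO$ and $\tau-2Y=\theta+\eps\OO$. So Lemma \ref{A4} yields \eqref{A}.
\end{proof}

The volume condition will fix the phase of the shock by means of the next lemma. There and below, $\theta-\theta_0\in[-d,d]$ may be treated as one more variable.

\begin{lem}\label{lem:theta}
Let $G$ be a function of $\theta-\theta_0\in[-d,d]$ which is controlled over $\B_\rho$. Then for $z\in\B_\rho$ the equation
\begin{equation}\label{mean}
\int_\theta^{\theta+2}(\Phi+z)\,d\tau=\eps G
\end{equation}
has exactly one solution $\theta$ with $|\theta-\theta_0|\le d$. It is controlled over $\B_\rho$, and
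\[
|\theta-\theta_0|\le(2\|z\|_0+C\eps)/c_0\le d/2 .
\]
\end{lem}

\begin{proof}
By \eqref{c0}, the difference of the two sides has $\theta$-derivative at most $-4c_0+2\rho+C\eps\le-c_0$. At $\theta_0$ its modulus is at most $2\|z\|_0+C\eps$. This gives existence, uniqueness, the bound, and Lipschitz dependence on $z$ and $\la$. For $k\ge2$ the higher derivatives with respect to $\la$ are bounded by implicit differentiation.
\end{proof}

\begin{lem}\label{lem:nf}
Let $\phi_0=\Phi+z$, and let $\theta$, $\phi_j$, $A_j$, $j=1,\dots,m$, be controlled over $\B_\rho$, with $|\theta-\theta_0|\le d$. Suppose that $\int_\theta^{\theta+2}\phi_0=\eps\OO$ and that on $I$
\begin{align}
\phi_j&=\phi_{j-1}(\tau-\eps A_j)+\tfrac\eps2F'+\eps^2\OO,\label{chain}\\
A_j&=\la-\phi_j-\frac12\int_\tau^{\theta+2}\phi_{j'}-\frac12\int_\theta^\tau\phi_{j''}+\eps\OO\label{chainA}
\end{align}
with some $j',j''\in\{0,\dots,m\}$ depending on $j$. Then the functions $z^j:=\phi_j-\Phi$ satisfy \eqref{rec}, and $\|z^j\|_0\le\rho+C\eps$.
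\end{lem}

\begin{proof}
Integrating \eqref{chain} and using Lemma \ref{A4}, we get
\begin{equation}\label{ints}
\int_a^b\phi_j=\int_a^b\phi_0+\eps\OO\qquad\text{for }a,b\in I .
\end{equation}
So the two integrals in \eqref{chainA} add up to $\int_\theta^{\theta+2}\phi_0+\eps\OO=\eps\OO$. Therefore
\[
A_j=w-z^j+\eps\OO .
\]
By \eqref{chain} we have $\|\phi_j-\phi_0\|_0=O(\eps)$, which gives the bound for $z^j$. By the choice of $\rho$, it follows that $A_j$ is negative at the left and positive at the right endpoint of $I$. Thus the increasing function $s^j=\tau-\eps A_j$ maps $I$ into $I$.

Since $\Phi$ is smooth, $\Phi(s^j)=\Phi+\eps w'(w-z^j)+\eps^2\OO$. We insert this into \eqref{chain} and use $ww'+F'/2=0$. The result is \eqref{rec}.
\end{proof}

We now build one period of the solution. Let $z\in\B_\rho$, $\phi_0:=\Phi+z$ and $|\theta-\theta_0|\le d$. Let $\phi_1,\dots,\phi_{2n}$ be unknown functions on $I$. For $i=0,\dots,n$ let $U_i$ be the wave on the line $x=i$, with local time $\tau=t-i$ and data
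\begin{equation}\label{data}
R=\phi_i+\eps q_i,\qquad S=\phi_{2n-i}-\eps q_i .
\end{equation}
Then $U_n$ satisfies \eqref{bc2} at $x=n$. The wave $U_0$ satisfies \eqref{bc2} at $x=0$ if $\phi_{2n}=\phi_0$.

We define vertices $X_i$ and fronts $\Gamma_i^\pm$, $i=0,\dots,n-1$, in the $(t,x)$-plane. Start with $X_0:=(\theta,0)$.
\begin{itemize}
\item $\Gamma_i^+$ is the front through $X_i$ which moves to the right, with $U_i$ behind it and $U_{i+1}(t+2,x)$ ahead of it.
\item $\Gamma_i^-$ is the front through $X_i+(2,0)$ which moves to the left, with $U_{i+1}$ behind it and $U_i$ ahead of it.
\item For $i\le n-2$, the vertex $X_{i+1}$ is the intersection of $\Gamma_i^+$ and $\Gamma_i^-$.
\end{itemize}
By Lemma \ref{A3} and induction, $X_i=(\theta+i,i)+\eps\OO$. So Lemma \ref{lem:cross} applies to all these fronts. We keep only their arcs between consecutive vertices. The last arcs $\Gamma_{n-1}^\pm$ are continued to the wall $x=n$, which they meet at times $t_\pm=\theta+n+\eps\OO$. At this stage $t_+$ and $t_-$ may differ.

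\begin{lem}\label{lem:chain}
One can choose $\theta$ and $\phi_1,\dots,\phi_{2n}$, controlled over $\B_\rho$, such that \eqref{trans} holds for all $2n$ fronts and
\begin{equation}\label{vol2}
\sum_{i=0}^{n-1}\int_{\Gamma_i^+}(v\,dx+u\,dt)=n+\eps^2\bigl(W_1(t_+)-W_0(\theta)\bigr),
\end{equation}
where $v,u$ on $\Gamma_i^+$ are taken from $U_i$. The functions $z^j=\phi_j-\Phi$ satisfy \eqref{rec} with $m=2n$, and $|\theta-\theta_0|\le C(\|z\|_0+\eps)$.
\end{lem}

\begin{proof}
We first keep $\theta$ as a variable. Since $q_i-q_{i+1}=F'/2$, condition \eqref{trans} has the form
\begin{equation}\label{sys}
\phi_j=\phi_{j-1}(\tau-\eps A_j)+\tfrac\eps2F'+\eps^2B_j ,
\end{equation}
with $j=i+1$ for $\Gamma_i^-$ and $j=2n-i$ for $\Gamma_i^+$. The functions $A_j,B_j$ are controlled with respect to $z$ and the unknowns, as long as the unknowns range over a ball of $\|\cdot\|_k$.

Given $(\phi_1,\dots,\phi_{2n})$, compute all $A_j,B_j$. Keeping these fixed, define new functions from \eqref{sys}, successively for $j=1,\dots,2n$. The old unknowns enter only through $\eps A_j$ and $\eps^2B_j$. So Lemma \ref{A2} gives a controlled solution of \eqref{sys}. It satisfies \eqref{chainA} by \eqref{A}, and \eqref{ints} by Lemma \ref{A4}.

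On $\Gamma_i^+$ we have $dt/dx=1+\eps\OO$. So \eqref{vu} gives
\[
v\,dx+u\,dt=\Bigl(1-\frac\eps\beta S+\eps^2\OO\Bigr)dx,\qquad S=\phi_{2n-i}\bigl(\theta+2(x-i)+\eps\OO\bigr)+\eps\OO .
\]
By Lemma \ref{A4} and \eqref{ints}, the left side of \eqref{vol2} equals
\[
n-\frac{n\eps}{2\beta}\int_\theta^{\theta+2}\phi_0+\eps^2\OO .
\]
Thus \eqref{vol2} has the form \eqref{mean}. We determine $\theta$ by Lemma \ref{lem:theta}, substitute it, and apply Lemma \ref{lem:nf}.
\end{proof}

Theorem \ref{thm:abs} now provides $z=\hat z$ with $\phi_{2n}=\phi_0$. For this choice
\begin{equation}\label{close}
\|\phi_j-\Phi\|_k\le C\eps,\qquad |\theta-\theta_0|\le C\eps .
\end{equation}
Both boundary conditions hold. The Rankine--Hugoniot conditions hold on all arcs, and by \eqref{jump} and \eqref{c0} so do the inequalities of Lax. It remains to show that the shock leaves the wall $x=n$ at the moment when it arrives there. No free parameter is left to arrange this, but it follows from the conservation of volume.

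\begin{lem}\label{lem:closure}
At the fixed point we have $t_+=t_-$.
\end{lem}

\begin{proof}
The form $\omega:=v\,dx+u\,dt$ is closed for each wave $U_i$. By the Rankine--Hugoniot conditions, its integral along an arc is the same for the two adjacent waves. Let $J_i$ be the sum of its integrals along $\Gamma_i^+$ and $\Gamma_i^-$, both oriented forward in time. Put
\[
J_{-1}:=\int_\theta^{\theta+2}\eps^2W_0'\,dt=0 .
\]

For $0\le i\le n-1$ we integrate the form $\omega$ of $U_i$ from $X_i$ to $X_i+(2,0)$ along two paths. The left path consists of $\Gamma_{i-1}^-$ and $\Gamma_{i-1}^++(2,0)$, or of the wall if $i=0$. It gives $J_{i-1}$. The right path consists of $\Gamma_i^+$ and $\Gamma_i^-$, joined by a segment of the wall if $i=n-1$. Hence $J_i=0$ for $i\le n-2$, and
\[
J_{n-1}=\int_{t_-}^{t_+}u_{n-1}(t,n)\,dt ,
\]
where $u_{n-1}$ is the velocity of $U_{n-1}$.

Next we integrate the form of $U_n$ from $(t_-,n)$ to $(t_++2,n)$, once along the two arcs and once along the wall. This gives
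\[
J_{n-1}=\int_{t_-}^{t_++2}\eps^2W_1'\,dt=\int_{t_-}^{t_+}\eps^2W_1'\,dt .
\]
Between $t_-$ and $t_+$ we have, by \eqref{vu} and \eqref{close},
\[
u_{n-1}(t,n)-\eps^2W_1'(t)=\frac\eps{2\beta}\bigl(\Phi(\theta_0)-\Phi(\theta_0+2)\bigr)+O(\eps^2).
\]
This function has no zero, and its integral from $t_-$ to $t_+$ vanishes. Hence $t_+=t_-$.
\end{proof}

Put $X_n:=(t_+,n)$. The arcs and their translates by $(2\Z,0)$ now cut the strip $\R\times[0,n]$ into cells. We use $U_i$ in the cell with lowest vertex $X_i$ and highest vertex $X_i+(2,0)$, and we extend periodically. The result is an entropy solution of \eqref{euler} and \eqref{bc}.

For this solution $\omega$ has a potential $\chi$ on the strip. We normalize it by $\chi(t,0)=\eps^2W_0(t)$. Then $\chi(t,n)-\eps^2W_1(t)$ is constant, and by \eqref{vol2} the constant is $n$. This is \eqref{vol}.

Assertions (i) and (ii) follow from \eqref{close}, \eqref{vu}, \eqref{jump} and Lemma \ref{lem:wave}. Assertion (iii) holds because all waves and fronts are controlled and $\la$ is one of their variables. \qed

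\section{Exponential stability at the fundamental resonance}\label{sec:st}

\subsection{Setting and main result}

Let $n=1$ and fix $\la\in(-\Lambda,\Lambda)$. Let $(\hat v,\hat u)$ be the solution constructed in Section \ref{sec:ex}. We prescribe Lipschitz initial data $v_0,u_0$ on $[0,1]$ at a time $t_0$ close to $\theta_0$, that is, when the shock is at the wall $x=0$. We require
\begin{equation}\label{comp}
u_0(1)=\eps^2W_1'(t_0),\qquad \int_0^1v_0\,dx=1+\eps^2\bigl(W_1(t_0)-W_0(t_0)\bigr).
\end{equation}
No compatibility is required at $x=0$, where the shock emerges. The data are compared with
\begin{align*}
v^*(x)&:=1-\frac\eps{2\beta}\bigl(\Phi(t_0+2-x)+\Phi(t_0+x)\bigr),\\
u^*(x)&:=\frac\eps{2\beta}\bigl(\Phi(t_0+2-x)-\Phi(t_0+x)\bigr).
\end{align*}

\begin{thm}\label{thm:st}
Suppose \eqref{p} and \eqref{F}. Then there are $\eps_1,\delta,\mu,C>0$ with the following property. Let $\eps\le\eps_1$, and suppose \eqref{comp} and
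\begin{equation}\label{small}
|t_0-\theta_0|\le\delta,\qquad \|v_0-v^*\|_1+\|u_0-u^*\|_1\le\delta\eps .
\end{equation}
Then \eqref{euler}--\eqref{vol} has an entropy solution $(v,u)$ for all $t\ge t_0$ with these initial data. It contains a single shock, which is reflected back and forth, and
\[
\|(v-\hat v,u-\hat u)(t,\cdot)\|_{L^1(0,1)}\le C\eps\,e^{-\mu\eps(t-t_0)} .
\]
The $\ell$-th reflection times of the two solutions differ by at most $Ce^{-\mu\eps\ell}$.
\end{thm}

\begin{rem}
The periodic solution has amplitude of order $\eps$. So \eqref{small} admits perturbations whose size is a fixed fraction of that amplitude. The boundary conditions are not dissipative, and no viscosity is present. The decay is caused by the shock alone.
\end{rem}

\subsection{Proof of Theorem \ref{thm:st}}

We keep $I$, $d$ and $\rho$ from Section \ref{sec:ex}, and we take $k=1$ and $L=\{\la\}$. For $\ell\in\Z$ let $i\in\{0,1\}$ have the parity of $\ell$. For a function $\phi$ on $I$, let $U_\ell[\phi]$ be the wave on the wall $x=i$ with local time $\tau=t-\ell$ and data
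\[
R=\phi+\eps q_i,\qquad S=\phi-\eps q_i .
\]
It satisfies the boundary condition on this wall.

\begin{lem}\label{lem:step}
Let $z\in\B_\rho$ and $\phi=\Phi+z$.

(i) There is exactly one $\theta=\Theta_\ell(z)$ with $|\theta-\theta_0|\le d$ such that $U_\ell[\phi]$ satisfies \eqref{vol} at the time $\ell+1+\theta$. It is controlled over $\B_\rho$.

(ii) There are a controlled function $\psi=\Phi+Z$ and a front which leaves the wall of $U_{\ell+1}$ at the time $\ell+1+\theta$, with the following property. The wave $U_\ell[\phi]$ ahead of the front and the wave $U_{\ell+1}[\psi]$ behind it form an entropy solution of \eqref{euler}--\eqref{vol}, until the front reaches the opposite wall. The pair $z,Z$ satisfies \eqref{rec} with $m=1$.

(iii) If $Z\in\B_\rho$, then the front arrives at the time $\ell+2+\Theta_{\ell+1}(Z)$.
\end{lem}

\begin{proof}
(i) By Lemmas \ref{lem:wave} and \ref{A4}, at the time $\ell+1+\theta$ we have
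\[
\int_0^1(R+S)\,dx=\int_\theta^{\theta+2}\phi+\eps\OO .
\]
By \eqref{vu}, condition \eqref{vol} therefore has the form \eqref{mean}, and Lemma \ref{lem:theta} applies.

(ii) For given $\psi$, take the front through the prescribed point. For both parities of $\ell$, condition \eqref{trans} reads
\[
\psi=\phi(\tau-\eps A)+\tfrac\eps2F'+\eps^2\OO ,
\]
with $A$ and $\OO$ controlled with respect to $z$ and $\psi$. Lemma \ref{A2} gives a controlled solution $\psi$. By \eqref{A} and Lemma \ref{lem:nf}, the pair $z,Z$ satisfies \eqref{rec}. By \eqref{jump} and \eqref{c0} we have $\zeta^+-\zeta^-\ge4c_0-2\rho-C\eps\ge c_0$, so the front is a Lax shock. Each wall is adjacent to the wave which satisfies its boundary condition. Hence the first equation in \eqref{euler} propagates \eqref{vol}.

(iii) Write the arrival time as $\ell+2+\theta'$. Then $|\theta'-\theta_0|\le d/2+C\eps\le d$. At this time $U_{\ell+1}[\psi]$ fills the tube and satisfies \eqref{vol}. Now use the uniqueness in (i).
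\end{proof}

\begin{lem}\label{lem:init}
Suppose \eqref{comp} and \eqref{small} with small $\delta$. Then there is $z$ with $\|z\|_1\le C(\delta+\eps)$ such that $U_{-1}[\Phi+z]$ takes the values $v_0,u_0$ at $t=t_0$. Moreover, $t_0=\Theta_{-1}(z)$.
\end{lem}

\begin{proof}
Let $R_0,S_0$ be the scaled invariants of the data, and put $\tau_1:=t_0+1$. Define
\[
D(y):=\begin{cases}R_0(1-y)-\eps q_1(\tau_1),&0\le y\le1,\\ S_0(1+y)+\eps q_1(\tau_1),&-1\le y\le0 .\end{cases}
\]
By \eqref{comp} this function is continuous at $y=0$. By \eqref{small} we have $D=\Phi(\tau_1+y)+D_1$ with $\|D_1\|_1\le C(\delta+\eps)$. We extend $D_1$ to $\R$ by constants.

For the wave $U_{-1}[\phi]$, in the coordinate $y=1-x$, put $\gamma(y):=\eta(\tau_1,y)$ for $y\ge0$ and $\gamma(y):=\xi(\tau_1,-y)$ for $y\le0$. Since $k=1$, we have $\gamma=\tau_1+y+\eps\OO$. The wave takes the prescribed values if
\[
\phi(\gamma(y))=D(y)-\eps\sgn(y)\bigl(q_1(\gamma(y))-q_1(\tau_1)\bigr)
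\]
for $|y|\le1$. We impose this for all $y\in\gamma^{-1}(I)$, a set which contains $[-1,1]$. By Lemma \ref{A3} and the smoothness of $\Phi$, the equation becomes
\[
\phi=\Phi+D_1(\tau-\tau_1+\eps\OO)+\eps\OO\qquad\text{on }I .
\]
Lemma \ref{A2} gives a solution, and the bound for $z=\phi-\Phi$ can be read off. The last assertion follows from \eqref{comp} and Lemma \ref{lem:step}(i).
\end{proof}

Let $T$ be the composition of the two maps $z\mapsto Z$ of Lemma \ref{lem:step}, first for $\ell=-1$ and then for $\ell=0$. By \eqref{rough}, it is defined on $\B_{\rho/2}$. It satisfies the hypotheses of Theorem \ref{thm:abs} with $m=2$, and with $\rho/2$ in place of $\rho$.

Let $z_{-1}$ be given by Lemma \ref{lem:init}. If $\delta$ and $\eps$ are small, Theorem \ref{thm:abs} shows that Lemma \ref{lem:step} can be applied indefinitely. This produces functions $z_\ell\in\B_\rho$ for all $\ell\ge-1$. By Lemma \ref{lem:step}(iii), the corresponding pieces fit together to an entropy solution for $t\ge t_0$ with a single shock.

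The periodic solution consists of waves and fronts of the same kind. It corresponds to the sequence $\hat z_\ell$ which equals $\hat z^0$ for even $\ell$ and $\hat z^1$ for odd $\ell$. It satisfies \eqref{vol} and \eqref{trans}. So, by the uniqueness statements in Lemmas \ref{lem:step}(i) and \ref{A2}, this sequence is an orbit of the same recursion. By \eqref{close} it lies in the ball to which Theorem \ref{thm:abs}(i) applies. Hence, with a smaller $\mu$,
\[
\|z_\ell-\hat z_\ell\|_0\le Ce^{-\mu\eps\ell}\qquad\text{for all }\ell\ge-1 .
\]
Waves, fronts and reflection times are controlled, so their differences obey the same bound. By \eqref{vu}, the two solutions therefore differ by $O(\eps e^{-\mu\eps\ell})$ where they use waves with the same index $\ell$. At each time, the rest of the tube has length $O(e^{-\mu\eps\ell})$, and there they differ by $O(\eps)$. Since $\ell=t-t_0+O(1)$, the theorem follows. \qed

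\appendix
\section{Appendix}\label{app}

Here we prove the rules for controlled families used above. Let $E$ be Seeley's extension operator \cite{Se} from a compact interval to $\R$, acting in one variable. It is linear and bounded with respect to $\|\cdot\|_0$ and every $\|\cdot\|_k$, so it preserves controlled families. We apply it whenever a lemma asks for a function defined on all of $\R$. Below, $\zeta$ stands for any further variables.

\begin{lem}\label{A1}
Let $G,H$ be controlled, and let $\mathcal A$ be a fixed affine map. Then the following families are controlled wherever they are defined: smooth functions of $(G,\la,\eps)$, the composition $G\circ(\mathcal A+H)$, and $\int_a^bG(s,\zeta)\,ds$ as a function of $(a,b,\zeta)$, with $a,b$ in a bounded interval. Moreover, if $\|H\|_k,\|\tilde H\|_k\le M$, then
\begin{align*}
\|G\circ(\mathcal A+\eps H)\|_k&\le(C_{\mathcal A}+C_M\eps)\|G\|_k,\\
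\|G\circ(\mathcal A+\eps H)-G\circ(\mathcal A+\eps\tilde H)\|_0&\le C\eps\|G\|_1\|H-\tilde H\|_0 .
\end{align*}
\end{lem}

\begin{proof}
The bounds in $\|\cdot\|_k$ follow from the chain rule. The bounds for differences follow from the Lipschitz continuity of the outer function, which holds because $k\ge1$.
\end{proof}

\begin{lem}\label{A2}
Let $\Gamma_\pi$, $\pi\in\PP$, be maps between functions on a fixed domain. Suppose that there is $C_0$ such that for every $M$, all small $\eps$ and $\|\psi\|_k,\|\tilde\psi\|_k\le M$ we have
\begin{align*}
\|\Gamma_\pi\psi\|_k&\le C_0+C_M\eps,\\
\|\Gamma_\pi\psi-\Gamma_{\tilde\pi}\tilde\psi\|_0&\le C_M\bigl(\operatorname{dist}(\pi,\tilde\pi)+\eps\|\psi-\tilde\psi\|_0\bigr).
\end{align*}
Then, for every $M\ge C_0+1$ and small $\eps$, the map $\Gamma_\pi$ has exactly one fixed point with $\|\psi\|_k\le M$. This fixed point is controlled over $\PP$.
\end{lem}

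\begin{proof}
The ball $\|\psi\|_k\le M$ is complete with respect to $\|\cdot\|_0$. For small $\eps$ it is mapped into itself, with contraction constant at most $1/2$. Two fixed points differ by at most $2C_M\operatorname{dist}(\pi,\tilde\pi)$.
\end{proof}

By Lemma \ref{A1}, the hypotheses hold for maps of the form
\[
\psi\mapsto G\circ(\mathcal A+\eps H)+\eps H^*,
\]
where $G$ does not depend on $\psi$ and $H,H^*$ are controlled with respect to $(\pi,\psi)$ on every ball. They also hold if this operation is repeated finitely often or followed by an integration.

\begin{lem}\label{A3}
Let $G$ be controlled, with first variable in $\R$.

(i) The map $s\mapsto s+\eps G(s,\zeta)$ has an inverse of the form $s\mapsto s+\eps\OO$.

(ii) On a bounded interval, the solution of $\sigma'(y)=\pm1+\eps G(\sigma,y,\zeta)$ with $\sigma(y_0)=s$ has the form $s\pm(y-y_0)+\eps\OO$, as a function of $(y,y_0,s,\zeta)$.
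\end{lem}

\begin{proof}
Denote the unknown correction by $\eps\psi$. Then Lemma \ref{A2} applies to the equations
\[
\psi=-G(s+\eps\psi,\zeta)\quad\text{and}\quad \psi=\int_{y_0}^yG\bigl(s\pm(y'-y_0)+\eps\psi,y',\zeta\bigr)\,dy',
\]
respectively.
\end{proof}

If $\phi$ is merely controlled, then $\phi(s+\eps\OO)-\phi(s)$ need not be of the form $\eps\OO$, because one derivative is lost. An integration restores it. This is our version of the smoothing effect in \cite{KR}.

\begin{lem}\label{A4}
Let $\phi(s,\zeta)$, $G(s,\zeta)$ and $H(b,\zeta)$ be controlled, with $s\in\R$. Then, as functions of $(a,b,\zeta)$ with $a,b$ in a bounded interval,
\[
\int_b^{b+\eps H}\phi\,ds=\eps\OO,\qquad \int_a^b\phi\bigl(s+\eps G(s,\zeta),\zeta\bigr)\,ds=\int_a^b\phi(s,\zeta)\,ds+\eps\OO .
\]
\end{lem}

\begin{proof}
The first integral equals $\eps H\int_0^1\phi(b+\vartheta\eps H,\zeta)\,d\vartheta$, which is $\eps\OO$.

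In the second we substitute $r=s+\eps G$. By Lemma \ref{A3}, $s=r+\eps\hat G(r,\zeta)$ with controlled $\hat G$. The limits change by $\eps\OO$, which is covered by the first assertion. So it remains to show that
\[
J(a,b,\zeta):=\int_a^b\phi\,\p_r\hat G\,dr
\]
is controlled.

For the bound on $\|J\|_k$ we may assume, by mollification, that $\phi$ and $\hat G$ are smooth. A derivative with respect to $a$ or $b$ removes the integral and leaves $\phi\,\p_r\hat G$, whose derivatives up to order $k-1$ are bounded. The other derivatives of $J$ are sums of terms
\[
\int_a^b\p^\alpha\phi\;\p_r\p^{\alpha'}\hat G\,dr,\qquad |\alpha|+|\alpha'|\le k .
\]
These are bounded if $|\alpha'|<k$. If $|\alpha'|=k$, then $\alpha=0$, and we integrate by parts.

Finally, the difference of two members of the family $J$ is
\[
\int_a^b(\phi_\pi-\phi_{\tilde\pi})\,\p_r\hat G_\pi\,dr+\int_a^b\phi_{\tilde\pi}\,\p_r(\hat G_\pi-\hat G_{\tilde\pi})\,dr .
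\]
After an integration by parts in the second term, both terms are bounded by $C\operatorname{dist}(\pi,\tilde\pi)$.
\end{proof}

\end{document}
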